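\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand\bC{{\mathbb C}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\CA{{\mathcal A}}
\newcommand\CB{{\mathcal B}}
\newcommand\CC{{\mathcal C}}
\newcommand\CE{{\mathcal E}}
\newcommand\CH{{\mathcal H}}
\newcommand\CK{{\mathcal K}}
\newcommand\CR{{\mathcal R}}
\newcommand\CZ{{\mathcal Z}}
\newcommand\fg{\mathfrak g}
\newcommand\fk{\mathfrak k}
\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\fp{\mathfrak p}
\newcommand\bi{{\mathbf i}}
\newcommand\res{{\mathsf r}}
\newcommand\Irr{\operatorname{Irr}}
\newcommand\End{\operatorname{End}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
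\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Simple modules of classical affine Hecke algebras]{On the number of simple modules of classical affine Hecke algebras at roots of unity and in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\CH_n$ be the three-parameter affine Hecke algebra for the root datum of $SO(2n+1)$ over an algebraically closed field of any characteristic. We assume only that the parameter $q$ of the type $A$ nodes satisfies $q^2\ne1$. We determine the Grothendieck groups of the $\CH_n$, together with their restriction operators, and deduce the number of simple modules with each central character. The answer is given by aperiodic multisegments and by an integrable module of an orthogonal Kac--Moody algebra. This extends the theorems of Ariki, Ariki--Mathas and Grojnowski on Grothendieck groups from type $A$ to the other classical types. It includes the eigenvalues $\pm1$, which lie outside the theory of Enomoto--Kashiwara and Varagnolo--Vasserot. As an application, we count the irreducible $\ell$-modular representations with Iwahori-fixed vectors of split classical $p$-adic groups.

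The proof starts from the principle of Ciubotaru and Heiermann that modules with separated support do not see the parameters of the two end nodes, and extends this comparison to arbitrary support.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field and let $q\in k^\times$. We assume throughout that $q^2\neq1$, so that the multiplicative order $e$ of $q$ satisfies $3\le e\le\infty$. Fix $a,b\in k$ and put
\[P(X)=(1-aX)(1-bX).\]
We denote by $\CH_n$ the affine Hecke algebra over $k$ for the root datum of $SO(2n+1)$ with parameters $(q,a,b)$; it is defined in subsection \ref{s:pres}. The Iwahori--Hecke algebras of the split $p$-adic groups $Sp(2n)$, $SO(2n+1)$ and $O(2n)$ are special cases.

For $i\in k^\times$, write $[i]=[i^{-1}]$ for the class of $i$ modulo inversion, and let $Q$ be the free commutative monoid on these classes. A central character of $\CH_n$ is an element $\nu=[i_1]+\dots+[i_n]$ of $Q$. The problem we consider is to find the number of simple $\CH_n$-modules with central character $\nu$.

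For $k=\bC$ and equal parameters, the answer is given by Kazhdan--Lusztig \cite{KL} when $q$ is not a root of unity, and by Xi \cite{Xi} when $q$ is not a root of the Poincar\'e polynomial. Kato's exotic geometry \cite{Ka} treats three parameters, away from roots of unity of small order and from certain coincidences between $a$ and $b$. At the other complex parameters, the simple modules correspond to the summands of a direct image complex (see \cite{CG}, \cite{G1}), and the difficulty is to say how many summands occur.

In type $A$ the problem was solved, over every field, by Ariki \cite{Ar}, Ariki--Mathas \cite{AM} and Grojnowski \cite{G2}. Enomoto and Kashiwara \cite{EK1} conjectured an analogue for $\CH_n$ in terms of symmetric crystals. It was proved in characteristic zero by Varagnolo--Vasserot \cite{VV}, and in type $D$ by Shan--Varagnolo--Vasserot \cite{SVV}; see also \cite{Mi} and \cite{Pr}. That theory excludes the eigenvalues $\pm1$, and hence the cosets $\pm q^{\bZ}$, which carry the trivial representations of $Sp(2n)$ and $O(2n)$. A graded presentation that includes these eigenvalues was given by Poulain d'Andecy--Walker \cite{PW}. To our knowledge, the number of simple modules has remained unknown.

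We now describe the answer. Let $\fg$ be the derived complex Kac--Moody algebra of the graph with vertex set $k^\times$ in which $i$ is joined to $qi$. It is a direct sum of copies of $\widehat{\mathfrak{sl}}_e$, or of $\mathfrak{sl}_\infty$ if $e=\infty$. Define an involution $\sigma$ on the Chevalley generators by
\[\sigma(e_i)=-e_{i^{-1}},\qquad \sigma(f_i)=-f_{i^{-1}},\]
and let $\fk=\fg^\sigma$. Let $N_i$ be the multiplicity of $i$ as a root of $P$, and let $V(\Lambda)$ be the irreducible $\fg$-module with highest weight $\Lambda=\sum_iN_i\Lambda_i$ and highest weight vector $v_\Lambda$. We grade it by $Q$, with $\deg v_\Lambda=0$ and $\deg f_i=[i]$. Let $L\subset V(\Lambda)$ be the $\fk$-submodule generated by the extremal vectors
\begin{equation}\label{e:extremal}
\Big(\prod_{\epsilon\in\Sigma}f_\epsilon^{N_\epsilon}\Big)v_\Lambda,\qquad \Sigma\subset\{1,-1\}\subset k^\times .
\end{equation}
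It is a sum of one, two or four irreducible integrable $\fk$-modules, so its graded dimension is given by the Weyl--Kac formula (Remark \ref{r:k}).

A \emph{segment} is a sequence $\Delta=(i,qi,\dots,q^{l-1}i)$, and its dual $\Delta^\vee$ is the segment formed by the inverses of its entries. A \emph{multisegment} $\fm$ will be a finite formal sum of segments, where $\Delta$ and $\Delta^\vee$ are identified. Its content $|\fm|\in Q$ is the sum of the classes of all its entries. We call $\fm$ \emph{aperiodic} if $e=\infty$ or if $\fm$ contains no sum $\Delta+q\Delta+\dots+q^{e-1}\Delta$.

The main result of the paper (Theorem \ref{t:main}) identifies the dual of the Grothendieck group of the tower $(\CH_n)$ with a module induced from $L$. In particular,
\begin{equation}\label{e:count}
\#\{\text{simple $\CH_n$-modules with central character }\nu\}=\sum_{\fm\text{ aperiodic}}\dim L_{\nu-|\fm|}.
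\end{equation}
When $ab\ne0$ and $a\notin b^{\pm1}q^\bZ$, the right hand side counts triples formed by an aperiodic multisegment and two $e$-regular partitions (Corollary \ref{c:generic}). Section \ref{s:padic} gives the consequences for $p$-adic groups. We do not treat $q=\pm1$, and we do not compute decomposition numbers.

The method comes from the work of Ciubotaru and Heiermann \cite{CH} on a conjecture of Lapid and Tadi\'c. For $k=\bC$ and $q>1$, they show that the modules whose support avoids the roots of $P$ and their inverses do not depend on $a$ and $b$. They do so by inverting a central element $\Omega$, and, at the eigenvalues $\pm1$, by observing that the two vector summands of Kato's exotic representation then play no role. We use an algebraic form of this idea: $\CH_n$ lies in an algebra $\CH^0_n$ without the parameters $a,b$, and the two agree once $\Omega$ is inverted.

In section \ref{s:zero} we show that the Grothendieck group of $\CH_n^0$ is spanned by modules induced from type $A$. In section \ref{s:compare} we carry the comparison across the locus $\Omega=0$, and find that the difference between the two algebras is accounted for by finite Hecke algebras of type $B$ (Theorem \ref{t:span}). The algebra that interpolates between $\CH_n$ and $\CH_n^0$ is modelled on Webster's tensor product algebras \cite{We}.

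\section{Affine Hecke algebras and their Grothendieck groups}

\subsection{The Bernstein presentation}\label{s:pres}
Let $\CA=k[X_1^{\pm1},\dots,X_n^{\pm1}]$. The Weyl group $W_n$ is generated by $s_0$, which inverts $X_1$, and by the transpositions $s_1,\dots,s_{n-1}$. In the skew group algebra $k(X_1,\dots,X_n)\rtimes W_n$, put
\[T_j=(1+s_j)g_j-1,\qquad g_0=\frac{P(X_1)}{1-X_1^2},\qquad g_j=\frac{X_j-qX_{j+1}}{X_j-X_{j+1}}\quad(j\ge1).\]

\begin{definition}
$\CH_n$ is the subalgebra generated by $\CA$ and $T_0,\dots,T_{n-1}$. For $a=b=0$, that is $P=1$, we denote it by $\CH^0_n$.
\end{definition}

The $T_j$ satisfy the braid relations, the relations $(T_0+1)(T_0+ab)=0$ and $(T_j+1)(T_j-q)=0$ for $j\ge1$, and
\begin{equation}\label{e:cross}
(T_j+1)f-s_j(f)(T_j+1)=g_j\,(f-s_j(f)),\qquad f\in\CA.
\end{equation}
See \cite[sections 3 and 5]{Lu}. These identities are polynomial in $q,a,b$ with integer coefficients, so they hold for all our parameters. By triangularity, the $T_w$, $w\in W_n$, form a basis of $\CH_n$ over $\CA$ on either side, and the relations above are a presentation. In the notation of \cite{CH}, one has $a=q^{m_+}$ and $b=-q^{m_-}$, and the variables are numbered in the opposite order.

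The algebra $\CH_n$ is finite over the central subalgebra $\CZ=\CA^{W_n}$. Its simple modules are therefore finite dimensional, and there are finitely many for each central character. All modules below are finite dimensional.

Put $D=(1+s_0)(1-X_1^2)^{-1}\in\CH^0_n$. Then
\begin{equation}\label{e:D}
T_0+1=D\,P(X_1),\qquad DX_1-X_1^{-1}D=-X_1^{-1}.
\end{equation}
In particular $\CH_n\subset\CH_n^0$.

For $0\le l\le m\le n$, let $H_{l,m}$ be the subalgebra generated by $X_{l+1}^{\pm1},\dots,X_m^{\pm1}$ and $T_{l+1},\dots,T_{m-1}$, and put $H_m=H_{0,m}$. Thus $H_{l,m}\cong H_{m-l}$ is an affine Hecke algebra of type $A$, and it commutes with $\CH^0_l$.

Let $\CC_n=H_n/(P(X_1))$ be the cyclotomic quotient, with $\CC_0=k$. If $ab\ne0$, it is a finite Hecke algebra of type $B_n$. By (\ref{e:cross}), every $\CC_n$-module becomes an $\CH_n$-module when $T_0$ acts by $-1$. We call this its \emph{inflation}.

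\subsection{Weights and induced modules}\label{s:weights}
For $\bi=(i_1,\dots,i_n)\in(k^\times)^n$, let $M_\bi$ be the generalized weight space of a module $M$. The intertwining elements $\phi_0=s_0P(X_1)\in\CH_n$ and $\phi_j=s_j(X_j-qX_{j+1})\in H_n$ map $M_\bi$ to $M_{s_0\bi}$ and $M_{s_j\bi}$ respectively, and
\begin{equation}\label{e:phi}
\phi_0^2=P(X_1)P(X_1^{-1}),\qquad \phi_j^2=(X_{j+1}-qX_j)(X_j-qX_{j+1}).
\end{equation}

For an $\CH_m$-module $M$ and an $H_r$-module $\pi$, put
\[M\ltimes\pi=\CH_{m+r}\otimes_{\CH_m\otimes H_{m,m+r}}(M\otimes\pi).\]
We will use the usual Mackey filtration of the restriction of $M\ltimes\pi$ to a parabolic subalgebra. It is indexed by double cosets in $W_{m+r}$, and its construction needs only the basis $T_w$, the braid relations and (\ref{e:cross}). In particular, the weights of $M\ltimes\pi$, with multiplicities, are the shuffles of the three sequences
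\begin{equation}\label{e:shuffle}
\bi,\qquad (j_t^{-1},\dots,j_1^{-1}),\qquad (j_{t+1},\dots,j_r),
\end{equation}
where $\bi$ is a weight of $M$, $(j_1,\dots,j_r)$ is a weight of $\pi$, and $0\le t\le r$.

Let $\res_i$ be the functor that takes the generalized $i$-eigenspace of the last variable. For $H_r$-modules, let $\res_i'$ be the same functor for the first variable. The Mackey filtration gives, in the Grothendieck group,
\begin{equation}\label{e:leibniz}
\res_i(M\ltimes\pi)=\res_iM\ltimes\pi+M\ltimes\res_i\pi+M\ltimes\res'_{i^{-1}}\pi .
\end{equation}
This is a case of Tadi\'c's structure formula \cite{Ta}.

Let $z$ be an indeterminate, and let $\pi_z$ be the twist of $\pi\otimes k(z)$ by $X_j\mapsto zX_j$. We \emph{specialize} a module over $k(z)$ by choosing a stable lattice over the local ring at $z=1$ and reducing it. By the Brauer--Nesbitt principle, the composition factors do not depend on the lattice. Finally, let $\pi^\vee$ be the twist of $\pi$ by the automorphism $X_j\mapsto X_{r+1-j}^{-1}$, $T_j\mapsto T_{r-j}$.

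\begin{lemma}\label{l:assoc}
The modules $M\ltimes\pi$ and $M\ltimes\pi^\vee$ have the same composition factors.
\end{lemma}

\begin{proof}
The entries of the weights of $M\ltimes\pi_z$ are of three kinds: they lie in $k^\times$, in $zk^\times$ or in $z^{-1}k^\times$. By (\ref{e:phi}), an intertwining element is bijective if it exchanges entries of different kinds, or if it inverts an entry outside $k^\times$. Hence $M\ltimes\pi_z$ is generated by the weight spaces whose last $r$ entries lie in $z^{-1}k^\times$. By the Mackey filtration, their sum is $M\otimes(\pi_z)^\vee$. We get a surjection $M\ltimes(\pi_z)^\vee\to M\ltimes\pi_z$ between modules of equal dimension, and we specialize it.
\end{proof}

\subsection{Type $A$}
Write $K(B)$ for the complexified Grothendieck group of an algebra $B$, and put
\[\CR=\bigoplus_{n\ge0}K(\CH_n),\qquad \CR_A=\bigoplus_{n\ge0}K(H_n).\]
Induction makes $\CR_A$ an algebra and $\CR$ an $\CR_A$-module. Let $\fn\subset\fg$ be the subalgebra generated by the $f_i$, and let $U=U(\fn)$. All these spaces are graded by $Q$ with finite dimensional pieces, and a star will denote the graded dual. The left hand side of (\ref{e:count}) is $\dim\CR_\nu$.

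We need the following theorem \cite{Ar,AM,G2}. It holds in every characteristic, and it also follows from \cite{KhL,BK,KK}.

\begin{theorem}\label{t:A}
The pairing $\langle f_{i_n}\cdots f_{i_1},\pi\rangle=\dim\pi_{(i_1,\dots,i_n)}$ is well defined and gives an algebra isomorphism $\CR_A\cong U^*$. It identifies $\bigoplus_nK(\CC_n)$ with the dual of the quotient $V(\Lambda)=Uv_\Lambda$ of $U$.
\end{theorem}

Since $K(\CH_m\otimes H_r)=K(\CH_m)\otimes K(H_r)$, it follows that $\CR^*$ is a $U$-module in which $f_i$ acts by the transpose of $\res_i$.

\subsection{Elliptic functionals}
Write $\fn=\f{}k_-\oplus\fp$, where $\sigma=1$ on $\fk_-$ and $\sigma=-1$ on $\fp$.

\begin{definition}
$\CE\subset\CR^*$ is the space of functionals that vanish on all $M\ltimes\pi$ with $\pi$ an $H_r$-module and $r>0$.
\end{definition}

\begin{proposition}\label{p:free}
The space $\CE$ is stable under $\fk_-$, and the natural map $U\otimes_{U(\fk_-)}\CE\to\CR^*$ is an isomorphism. In particular,
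\begin{equation}\label{e:dim}
\dim\CR_\nu=\sum_\mu\dim S(\fp)_{\nu-\mu}\,\dim\CE_\mu .
\end{equation}
\end{proposition}

\begin{proof}
Let $c:\CR^*\to\CR^*\otimes U$ be the transpose of induction, so that $\CE=\{\xi\mid c(\xi)=\xi\otimes1\}$. Let $\fn$ act on $U$ by $x\star u=xu-u\sigma(x)$. Formula (\ref{e:leibniz}) says that $c$ commutes with the $f_i$, so $c$ is a map of $\fn$-modules. As $x\star1=0$ for $x\in\fk_-$, the first claim follows.

For $x\in\fp$ we have $x\star u=xu+ux$. Hence, for $x_1,\dots,x_r\in\fp$ and $\xi\in\CE$,
\[c(x_1\cdots x_r\xi)\equiv2^r\,\xi\otimes x_1\cdots x_r\pmod{\CR^*\otimes U_{<r}},\]
where $U_{<r}$ refers to the Poincar\'e--Birkhoff--Witt filtration. The map is therefore injective, and the inequality $\ge$ holds in (\ref{e:dim}).

Symmetrization identifies the coalgebras $S(\fn)$ and $U$, and hence the algebras $\CR_A$ and $S(\fn^*)$. The involution $\pi\mapsto\pi^\vee$ is the transpose of the anti-automorphism $f_i\mapsto f_{i^{-1}}$ of $U$, which equals $-\sigma$ on $\fn$. By Lemma \ref{l:assoc}, $\fk_-^*$ acts by zero on $\CR$, so that $\CR_A$ acts through $S(\fp^*)$. By the graded Nakayama lemma, $\CR$ is generated by a graded subspace isomorphic to $\CE^*$. This gives the opposite inequality.
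\end{proof}

Let $Q_0\subset Q$ be the submonoid generated by $[1]$ and $[-1]$. The next proof adapts the uniqueness argument of the Langlands classification. An odd function on $k^\times$ takes the place of the logarithm of the absolute value.

\begin{proposition}\label{p:gen}
The $\fk_-$-module $\CE$ is generated by the spaces $\CE_\nu$ with $\nu\in Q_0$.
\end{proposition}

\begin{proof}
By Proposition \ref{p:free}, $\CE/\fk_-\CE\cong\CR^*/\fn\CR^*$. Suppose therefore that $0\ne\xi\in\CR_\nu$ is killed by all $\res_i$; we must show that $\nu\in Q_0$. By Theorem \ref{t:A}, the restriction of $\xi$ to $\CH_m\otimes H_{m,n}$ is zero for all $m<n$.

Let $\zeta:k^\times\to\bZ$ be any function with $\zeta(i^{-1})=-\zeta(i)$, and extend it additively to sequences. Let $(h,m)$ be the lexicographically largest of the pairs $(\zeta(i_{m+1},\dots,i_n),m)$, where $0\le m\le n$ and $\bi$ is a weight of a simple module occurring in $\xi$. Assume that $h>0$, so that $m<n$. Let $F(M)$ be the sum of the $M_\bi$ with $\zeta(i_{m+1},\dots,i_n)=h$. The functor $F$ is the part of restriction to $\CH_m\otimes H_{m,n}$ that belongs to certain central characters. Hence $F(\xi)=0$.

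Let $M$ be a simple module occurring in $\xi$ with $F(M)\ne0$, and let $\tau\otimes\pi$ be a simple submodule of $F(M)$. Then $M$ is a quotient of $\tau\ltimes\pi$. By maximality, $\zeta\le0$ on every final part of a weight of $\tau$, and $\zeta>0$ on every nonempty initial part of a weight of $\pi$.

Now consider the last $r=n-m$ entries of a shuffle (\ref{e:shuffle}). They consist of a final part of $\bi$, the inverses of an initial part of $(j_1,\dots,j_r)$, and $(j_{u+1},\dots,j_r)$ for some $u\ge t$. The value of $\zeta$ on them is at most $h-\zeta(j_1,\dots,j_u)$. It can equal $h$ only if $u=0$, and then the shuffle is trivial. So $F(\tau\ltimes\pi)=\tau\otimes\pi$, and $F$ kills every proper submodule of $\tau\ltimes\pi$.

It follows that $M$ is the only simple quotient of $\tau\ltimes\pi$. Thus $F(M)$ is simple and determines $M$. This contradicts $F(\xi)=0$, and therefore $h=0$.

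Applying this to $\zeta$ and to $-\zeta$, we see that $\zeta$ vanishes on every entry of every weight considered. As $\zeta$ is arbitrary, all the entries are $\pm1$.
\end{proof}

\section{The algebra without parameters}\label{s:zero}

\subsection{The fixed-point subalgebra}
Let $J=cq^\bZ$ be a coset in $k^\times$, and let $\fn_J$ be the corresponding summand of $\fn$. We use its loop realization \cite[chapter 7]{Kac}. Let $E_{rs}$, for integers $r<s$, be periodic matrix units: $E_{rs}=E_{r+e,s+e}$, $E_{rt}E_{ts}=E_{rs}$, and $E_{rt}E_{us}=0$ if $t\not\equiv u$. Congruences are modulo $e$, and are equalities if $e=\infty$. Then $f_{cq^r}=E_{r,r+1}$. The algebra $\fn_J$ consists of the combinations of the $E_{rs}$ such that, if $e<\infty$, the coefficients of the $E_{r,r+le}$ sum to zero for each $l\ge1$. We attach to $E_{rs}$ the segment $(cq^r,\dots,cq^{s-1})$. The involution $-\sigma$ then permutes the matrix units by $\Delta\mapsto\Delta^\vee$.

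\begin{lemma}\label{l:aper}
The dimension of $S(\fp)_\nu$ is the number of aperiodic multisegments of content $\nu$.
\end{lemma}

\begin{proof}
Without the trace conditions, $\fp$ would have a basis indexed by the segments modulo duality, and $S(\fp)$ would have a basis indexed by all multisegments. If $e<\infty$, there is one trace condition on $\fp$ for each set $J\cup J^{-1}$ and each $l\ge1$. It lies in degree $l\delta$, where $\delta=\sum_{i\in J}[i]$, so it multiplies the generating series by $1-x^{l\delta}$. Discarding the multisegments that contain $\Delta+q\Delta+\dots+q^{e-1}\Delta$, where $\Delta$ has length $l$ and entries in $J$, has the same effect.
\end{proof}

\begin{definition}
We call $\nu\in Q$ \emph{small} if $\nu=[x]+\sum_{\epsilon\in\Sigma}[\epsilon]$, where $x\ne\pm1$, $\Sigma\subset\{1,-1\}$, and $[x]=[\epsilon q]$ for every $\epsilon\in\Sigma$.
\end{definition}

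\begin{lemma}\label{l:kgen}
The Lie algebra $\fk_-$ is generated by elements of small degree.
\end{lemma}

\begin{proof}
If $J\ne J^{-1}$, then $(\fn_J\oplus\fn_{J^{-1}})^\sigma\cong\fn_J$ is generated by the $f_i-f_{i^{-1}}$.

Suppose that $J=J^{-1}$. Then $\sigma(E_{rs})=-E_{s'r'}$ for a reflection $r\mapsto r'=\kappa-r$ of $\bZ$, and $cq^r=\pm1$ if and only if $r+1\equiv r'$. The algebra $\fn_J^\sigma$ is spanned by the elements $F_{rs}=E_{rs}-E_{s'r'}$. For $r<t<s$ with $t\not\equiv r',s'$, one computes
\[[F_{rt},F_{ts}]=\begin{cases}F_{rs},&r\not\equiv s,\\ F_{rs}-F_{t,t+s-r},&r\equiv s.\end{cases}\]
If $r\equiv s$, choose $t\not\equiv r,r'$, which is possible because $e\ge3$. Adding the formulas for the residue classes of $t$ and $t'$ expresses $2F_{rs}$ as a sum of brackets.

It remains to consider the nonzero $F_{rs}$ for which every $t$ with $r<t<s$ is congruent to $r'$ or $s'$. Then $s-r\le3$.
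\begin{itemize}
\item If $s-r=1$, the entry of the segment is not $\pm1$, since $F_{rs}\ne0$.
\item If $s-r=2$, one entry is $\pm1$, and the other is not because $q^2\neq1$.
\item If $s-r=3$, the congruences $r+1\equiv s'$ and $r+2\equiv r'$ would give $2\equiv0$. So $r+1\equiv r'$ and $r+2\equiv s'$, and the two outer entries are $1$ and $-1$.
\end{itemize}
In each case the degree is small.
\end{proof}

\subsection{Two families of central characters}

\begin{lemma}\label{l:Q0}
If $\nu\in Q_0$, then $\CH^0_n$ has exactly one simple module with central character $\nu$.
\end{lemma}

\begin{proof}
The element $\Theta=\prod_{i<j}\prod_{\pm,\pm}(1-qX_i^{\pm1}X_j^{\pm1})$ of $\CZ$ does not vanish at $\nu$. After inverting it, $\CH^0_n$ is generated by $\CA[\Theta^{-1}]$ and the Demazure operators of $Sp(2n)$, namely $D$ and the $(1+s_j)(1-X_{j+1}/X_j)^{-1}$. These act faithfully and $\CZ$-linearly on $\CA$.

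Since $Sp(2n)$ is simply connected, $\CA$ is free over $\CZ$, and the Demazure operator $D_{w_0}$ of the longest element defines a perfect pairing $(f,g)\mapsto D_{w_0}(fg)$. Both facts hold over $\bZ$; see \cite{St} and \cite[section 1]{KL}. Hence $\CA D_{w_0}\CA=\End_\CZ(\CA)$, and $\CH^0_n[\Theta^{-1}]$ is a matrix algebra over $\CZ[\Theta^{-1}]$.
\end{proof}

\begin{lemma}\label{l:small}
If $\nu$ is small, then $\CH^0_n$ has at most $2^{n-1}$ simple modules with central character $\nu$.
\end{lemma}

\begin{proof}
Here $n\le3$. Let $M$ be such a module, and choose a weight $\bi$ of $M$ in which the position $j$ of the entry $x^{\pm1}$ is minimal. Suppose that $j>1$. Then $\phi_{j-1}$ kills $M_\bi$. As $q^2\ne1$, one of the two factors of $\phi_{j-1}^2$ in (\ref{e:phi}) is invertible on $M_\bi$. So $X_{j-1}=\gamma X_j$ on $M_\bi$, with $\gamma=q^{\pm1}$. If $j=3$, then $\phi_1$ is bijective on $M_\bi$, and we replace $\bi$ by $s_1\bi$.

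In both cases, we now have $i_1=\pm1$ and $X_1=\gamma X_j$ on $M_\bi\ne0$. The operator $D$ preserves $M_\bi$ and commutes with $X_j$, so it commutes with $X_1$ on $M_\bi$. By (\ref{e:D}), $(X_1-X_1^{-1})D=-X_1^{-1}$ on $M_\bi$. This is impossible, since $X_1-X_1^{-1}$ is nilpotent there.

Hence $j=1$. Using $\phi_0$, and $\phi_2$ if $n=3$, we see that all these simple modules share one weight $\bi$ with $i_1=x$. They are thus quotients of $\CH^0_n\otimes_\CA k_\bi$, in which $\bi$ has multiplicity $2^{n-1}$.
\end{proof}

For an $H_n$-module $\pi$, put $I^0(\pi)=\CH^0_n\otimes_{H_n}\pi$.

\begin{theorem}\label{t:zero}
The space $K(\CH^0_n)$ is spanned by the classes of the modules $I^0(\pi)$.
\end{theorem}

\begin{proof}
Take $P=1$. If $0\ne\nu\in Q_0$, then $S(\fp)_\nu\ne0$, so $\CE_\nu=0$ by (\ref{e:dim}) and Lemma \ref{l:Q0}. Proposition \ref{p:gen} gives $\CE=U(\fk_-)\CE_0$.

If $\nu$ is small, there are $2^{n-1}$ aperiodic multisegments of content $\nu$: one chooses which elements of $\Sigma$ lie in the same segment as $x^{\pm1}$. So $\CE_\nu=0$ by (\ref{e:dim}) and Lemmas \ref{l:aper} and \ref{l:small}. By Lemma \ref{l:kgen}, $\fk_-$ kills $\CE_0$. Hence $\CE=\CE_0$, which means that the $\CR_A$-module $\CR$ is generated in degree $0$.
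\end{proof}

\begin{remark}
For $P=1$ we have obtained $\CR^*\cong U/U\fk_-$. When $e=\infty$ and the coset does not contain $\pm1$, this is the classical limit of the presentation found by Enomoto and Kashiwara \cite{EK2} for their module $V_\theta(0)$.
\end{remark}

\section{Comparison of parameters}\label{s:compare}

\subsection{An interpolating algebra}
We return to an arbitrary $P$ and fix $n$. For $j\le m$, put
\[p_{j,m}=P(X_{j+1})\cdots P(X_m),\qquad \Omega_m=\prod_{i=1}^mP(X_i)P(X_i^{-1}).\]
The element $\Omega_m$ is central in $\CH^0_m$. For $l<m<n$, we claim that
\begin{equation}\label{e:slide}
P(X_{l+1})T_{l+1}\cdots T_m-T_{l+1}\cdots T_mP(X_{m+1})\in H_{l+1,m+1}\,H_{l,m}.
\end{equation}
Indeed, by (\ref{e:cross}) the difference is a linear combination of terms
\[(T_{l+1}\cdots T_{i-1}X_i^c)\,(X_{i+1}^dT_{i+1}\cdots T_m),\qquad l<i\le m,\]
and the two factors of such a term commute. For $l=m$ the products of the $T$'s are empty and the difference is zero.

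\begin{lemma}\label{l:omega}
For $j\le m$, one has $\CH^0_m\,p_{j,m}\subset\CH_m\CH^0_j$. In particular, $\Omega_m\CH^0_m\subset\CH_m$ and $\CH_m[\Omega_m^{-1}]=\CH^0_m[\Omega_m^{-1}]$.
\end{lemma}

\begin{proof}
By induction, it suffices to show that $\CH^0_{m+1}P(X_{m+1})\subset\CH_{m+1}\CH^0_m$. The minimal representatives of $W_{m+1}/W_m$ give
\[\CH^0_{m+1}=H_{m+1}\CH^0_m+H_{m+1}DT_1\cdots T_m\CH^0_m,\]
and $P(X_{m+1})$ commutes with $\CH^0_m$. By (\ref{e:D}) and (\ref{e:slide}), the element
\[DT_1\cdots T_mP(X_{m+1})-(T_0+1)T_1\cdots T_m\]
is zero if $m=0$. If $m>0$, it lies in $DH_{1,m+1}H_m=H_{1,m+1}DH_m\subset H_{m+1}\CH^0_m$.
\end{proof}

\begin{remark}
The last equality of the lemma is the independence of parameters of \cite[Proposition 3.11 and section 4.1]{CH}, in a form that holds for all $k$ and $q$. Since we adjoin $D$ rather than the reflection $s_0$, there is no need to invert the elements $X_i^2-1$.
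\end{remark}

For $0\le l,j\le n$, define subspaces of $\CH^0_n$ by
\[B_{lj}=\sum_{m=\max(l,j)}^nH_{l,n}\,\CH^0_m\,p_{j,m}\,H_{j,n}.\]

\begin{proposition}\label{p:B}
\begin{enumerate}
\item[(i)] $B_{hl}B_{lj}\subset B_{hj}$.
\item[(ii)] $B_{lj}\subset\CH_n\CH^0_j$, and $B_{00}=\CH_n$.
\item[(iii)] $B_{ll}=\CH^0_lH_{l,n}+\sum_{m>l}B_{lm}B_{ml}$, and $P(X_{l+1})\in B_{l,l+1}B_{l+1,l}$ for $l<n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Clearly $B_{l+1,j}\subset B_{lj}$, and $B_{lj}$ is stable under left multiplication by $\CH^0_l$ and by $H_{l,n}$. For (i), it is therefore enough to prove that
\[P(X_{l+1})B_{lj}\subset B_{l+1,j}.\]
The algebra $H_{l,l+1}H_{l+1,n}$ commutes with $P(X_{l+1})$ and preserves $B_{l+1,j}$. As a left module over it, $H_{l,n}$ is generated by the elements $T_{l+1}\cdots T_c$, $l\le c<n$. Put $C_m=\CH^0_mp_{j,m}H_{j,n}$ for $m\ge l,j$. We must show that
\[P(X_{l+1})T_{l+1}\cdots T_c\,C_m\subset B_{l+1,j}.\]

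If $c<m$, then $m>l$ and the left hand side lies in $C_m\subset B_{l+1,j}$. If $c\ge m$, then $T_{m+1}\cdots T_c$ preserves $C_m$, so we may assume that $c=m$. Apply (\ref{e:slide}). The main term $T_{l+1}\cdots T_mP(X_{m+1})C_m$ lies in $C_{m+1}$. The other terms occur only if $m>l$, and they lie in $H_{l+1,n}C_m$. This proves (i).

The inclusion in (ii) follows from Lemma \ref{l:omega}. Moreover, $B_{00}$ is an algebra that contains $H_n$ and $DP(X_1)$, so it equals $\CH_n$. Part (iii) is immediate from the definition.
\end{proof}

Let $\CB$ be the algebra of matrices with $(l,j)$-entry in $B_{lj}$, and let $1_0,\dots,1_n$ be its diagonal idempotents. It is finite over $\CZ$, and $1_0\CB1_0=\CH_n$.

\subsection{Induced modules}

\begin{proposition}\label{p:standard}
Let $S$ be the inflation of a $\CC_{n-r}$-module and let $\pi$ be an $H_r$-module. There is a $\CB$-module $N$ such that $1_lN=0$ for $l>r$, and
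\[[1_rN]=[I^0(\pi)\otimes S]\ \text{ in }K(\CH^0_r\otimes H_{r,n}),\qquad [1_0N]=[S\ltimes\pi]\ \text{ in }K(\CH_n).\]
\end{proposition}

\begin{proof}
We first separate the support of $\pi$ by twisting it. Let $M=S\ltimes\pi_z$. Call an entry of a weight \emph{constant} if it lies in $k^\times$. Let $M_l$ be the sum of the weight spaces of $M$ whose first $l$ entries are nonconstant, and let $M'_l$ be the sum of the other weight spaces. Both are stable under $\CH_l\otimes H_{l,n}$. The element $\Omega_l$ is invertible on $M_l$, and $M_l=0$ for $l>r$. Put $J_l=\CH^0_lp_{0,l}$, which is contained in $\CH_l$ by Lemma \ref{l:omega}.

(a) \emph{One has $J_lM'_l=0$.} Consider the Mackey filtration of $M$ over $\CH_1\otimes H_{1,n}$. The pieces that contribute to $M_1'$ are indexed by the number $t$ in (\ref{e:shuffle}). They have distinct central characters for $H_{1,n}$, so $M'_1$ is their direct sum. On each of them $\CH_1$ acts through its action on $S$. Hence $P(X_1)$ and $T_0+1$ kill $M_1'$, and so does $J_1$.

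For $l>1$, we can move the first constant entry of a weight to the front by bijective intertwining elements. Thus $M'_l=H_lM'_1$. As $p_{0,l}$ is central in $H_l$, Lemma \ref{l:omega} gives $J_lH_l=J_l\subset\CH_lJ_1$, and (a) follows.

(b) \emph{The space $\bigoplus_lM_l$ is a $\CB$-module.} We have $B_{l0}=\sum_{m\ge l}H_{l,n}J_mH_n$, so $B_{l0}M\subset M_l$ by (a). For $h\in B_{lj}$, the element $hp_{0,j}$ lies in $B_{l0}\subset\CH_n$. We may therefore define
\[h\cdot v=(hp_{0,j})(p_{0,j}^{-1}v)\in M_l,\qquad v\in M_j,\]
where the inverse is taken on $M_j$. To see that this is an action, it suffices to check that
\begin{equation}\label{e:action}
h\cdot(gv)=(hg)v,\qquad h\in B_{lj},\ g\in B_{j0},\ v\in M.
\end{equation}
Since $H_{j,n}$ commutes with $p_{0,j}$, we may assume that $g\in J_m$ for some $m\ge j$. If $v\in M'_m$, then both sides vanish by (a), because $hg\in\CH_n\CH^0_jJ_m=\CH_nJ_m$. If $v\in M_m$, write $v=\Omega_mv'$ with $v'\in M_m$, and $\Omega_m=p_{0,j}\omega$. Then $gv=p_{0,j}\,\omega gv'$ with $\omega gv'\in M_m\subset M_j$. Hence
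\[h\cdot(gv)=(h\Omega_mg)v'=(hg)v,\]
which proves (\ref{e:action}).

(c) The action of $\CH^0_r\otimes H_{r,n}\subset B_{rr}$ on $M_r$ extends that of $\CH_r\otimes H_{r,n}$. A single piece of the Mackey filtration contributes to $M_r$, namely $(\CH_r\otimes_{H_r}\pi_z)\otimes S$. Since $\Omega_r$ is invertible on $\pi_z$, Lemma \ref{l:omega} identifies $M_r$ with $I^0(\pi_z)\otimes S$.

Finally, intersecting an $\CH_n$-stable lattice in $M$ with the $M_l$ gives a $\CZ$-stable lattice in $\bigoplus_lM_l$. As $\CB$ is finite over $\CZ$, it generates a $\CB$-stable lattice. Its specialization $N$ has the required properties.
\end{proof}

\begin{theorem}\label{t:span}
\begin{enumerate}
\item[(i)] There is a canonical injection, compatible with central characters,
\[\Irr\CH_n\hookrightarrow\bigsqcup_{r=0}^n\Irr\CH^0_r\times\Irr\CC_{n-r}.\]
\item[(ii)] The space $K(\CH_n)$ is spanned by the classes of the modules $S\ltimes\pi$, where $0\le r\le n$, $S$ is inflated from $\CC_{n-r}$, and $\pi$ is an $H_r$-module.
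\end{enumerate}
\end{theorem}

\begin{proof}
Let $N$ be a simple $\CB$-module and let $r$ be maximal with $1_rN\ne0$. Then $1_rN$ is a simple $B_{rr}$-module that determines $N$. By Proposition \ref{p:B}(iii), it is a simple module for $\CH^0_r\otimes\CC_{n-r}$, and this structure determines the action of $B_{rr}$. Every simple $\CH_n$-module is $1_0N$ for a unique simple $N$. This gives (i).

Let $\CK_r\subset K(\CB)$ be spanned by the simple modules that are killed by all $1_l$ with $l>r$, and let $\CK_{-1}=0$. We have just seen that $N\mapsto1_rN$ induces an injection
\[\CK_r/\CK_{r-1}\hookrightarrow K(\CH^0_r)\otimes K(\CC_{n-r}).\]
By Theorem \ref{t:zero}, the images of the modules of Proposition \ref{p:standard} span the target. By induction on $r$, these modules span $K(\CB)$. Applying $1_0$ gives (ii).
\end{proof}

\subsection{The Grothendieck group}
The vertices $1$ and $-1$ are not adjacent. So the vectors (\ref{e:extremal}) are killed by all positive root spaces of $\fg$, except possibly those spanned by $e_1$ and $e_{-1}$. Elements of $\fk$ have no component along $e_{\pm1}$. These vectors are thus highest weight vectors for $\fk$, and they generate $L$ under $\fk_-$.

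\begin{theorem}\label{t:main}
Let $k$ be an algebraically closed field, let $q\in k^\times$ satisfy $q^2\ne1$, and let $a,b\in k$. There is an isomorphism of $Q$-graded $U(\fn)$-modules
\[\Big(\bigoplus_{n\ge0}K(\CH_n)\Big)^*\cong U(\fn)\otimes_{U(\fk_-)}L,\]
where $f_i$ acts on the left hand side by the transpose of $\res_i$. In particular, formula (\ref{e:count}) holds for every central character $\nu$.
\end{theorem}

\begin{proof}
Inflation commutes with the $\res_i$. By Theorem \ref{t:A}, its transpose is a $U$-linear map $\rho:\CR^*\to V(\Lambda)$. By Theorem \ref{t:span}(ii), $\rho$ is injective on $\CE$. In view of Proposition \ref{p:free} and Lemma \ref{l:aper}, we only have to show that $\rho(\CE)=L$.

By Proposition \ref{p:gen}, it suffices to find $\CE_\nu$ for $\nu\in Q_0$. For such $\nu$, the space $S(\fp)_\nu$ is one dimensional. The space $V(\Lambda)_\nu$ is one dimensional if each $[\epsilon]$ occurs at most $N_\epsilon$ times in $\nu$, and is zero otherwise. Since $\deg P\le2$, only the following cases need to be examined. In each of them we count simple modules and use (\ref{e:dim}).

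(a) $\nu=[\epsilon]$ and $N_\epsilon\ge1$. The one dimensional modules are given by $X_1=\epsilon$ and $T_0\in\{-1,-ab\}$. The two dimensional principal series is therefore reducible, and there are no other simple modules. Now $ab=1$ if and only if $N_\epsilon=2$. So $\CE_\nu\ne0$ if $N_\epsilon=1$, and $\CE_\nu=0$ if $N_\epsilon=2$.

(b) $\nu=2[\epsilon]$ and $N_\epsilon=2$. The two dimensional principal series of $H_2$ with weight $(\epsilon,\epsilon)$ is simple, because $q\neq1$. On it, $X_1$ is not a scalar and $(X_1-\epsilon)^2=0$. Both $T_0=-1$ and $T_0=-\epsilon X_1$ satisfy the relations of $\CH_2$; for the braid relation, use $T_1X_1T_1=qX_2$. We get two simple modules, so $\CE_\nu\ne0$.

(c) $\nu=[1]+[-1]$, where $1\ne-1$ and $N_1=N_{-1}=1$. The principal series of $H_2$ with weight $(1,-1)$ is simple, because $q\neq-1$, and $X_1^2=1$ on it. The four choices $T_0=\pm1,\pm X_1$ satisfy the relations of $\CH_2$. We get four simple modules, so $\CE_\nu\ne0$.

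Thus $\sum_{\nu\in Q_0}\rho(\CE_\nu)$ is exactly the span of the vectors (\ref{e:extremal}), and $\rho(\CE)=L$.
\end{proof}

\begin{remark}\label{r:k}
(i) The algebra $\fk$ has one summand for each set $J\cup J^{-1}$. This summand is of type $A$ if $J\neq J^{-1}$. If $J=J^{-1}$, the formula $\sigma(E_{rs})=-E_{s'r'}$ shows that it is orthogonal. For $e=\infty$, it has type $D_\infty$ if $J$ meets $\{\pm1\}$, and type $B_\infty$ otherwise. For $e<\infty$, it is the affinization of $\mathfrak{so}_e$, untwisted if $J$ meets $\{\pm1\}$ and twisted otherwise.

The module $V(\Lambda)$ is unitarizable, and $\fk$ is stable under taking adjoints. So the distinct vectors (\ref{e:extremal}) generate irreducible, integrable and mutually orthogonal $\fk$-modules.

(ii) If $P(1)P(-1)\ne0$, then $\CR^*$ is a cyclic $U$-module. In this case the formal characters of the simple $\CH_n$-modules are linearly independent.
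\end{remark}

\subsection{Parameters in different cosets}
For a partition $\lambda$ and $c\in k^\times$, put $|\lambda|_c=\sum_{(r,s)\in\lambda}[cq^{s-r}]$, the sum being over the boxes of $\lambda$. Recall that $\lambda$ is $e$-regular if no part is repeated $e$ times.

\begin{corollary}\label{c:generic}
Assume that $ab\ne0$ and $a\notin b^{\pm1}q^\bZ$. Then $L=V(\Lambda)$, and the injection of Theorem \ref{t:span}(i) is a bijection. The number of simple $\CH_n$-modules with central character $\nu$ equals the number of triples $(\fm,\lambda,\mu)$, with $\fm$ an aperiodic multisegment and $\lambda,\mu$ two $e$-regular partitions, such that
\[|\fm|+|\lambda|_{a^{-1}}+|\mu|_{b^{-1}}=\nu .\]
\end{corollary}

\begin{proof}
Both $V(\Lambda)$ and $L$ are tensor products of two factors, attached to the disjoint sets $a^{\pm1}q^\bZ$ and $b^{\pm1}q^\bZ$. It suffices to compare them in degrees supported on one of these sets. A $\CC_n$-module of such a degree is a module for the finite Hecke algebra $\CH_{S_n}$, with $X_1$ acting by a fixed scalar. We have to show that inflation is injective from $K(\CH_{S_n})$ to the quotient of $K(\CH_n)$ by the properly induced modules.

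Let $R=\bigoplus_nK(\CH_{S_n})$. Through the decomposition map, it is a quotient of the Hopf algebra of symmetric functions. Let $\CH_{W_n}$ be the span of the $T_w$. As $ab\notin q^\bZ$, the theorem of Dipper and James \cite{DJ} gives $\bigoplus_nK(\CH_{W_n})=R\otimes R$, with Specht modules corresponding to tensor products of Specht modules. We order the factors so that inflation followed by restriction to $\CH_{W_n}$ is $y\mapsto1\otimes y$.

Under this identification, induction from $\CH_{W_m}\otimes\CH_{S_r}$ is multiplication by the coproduct of the second factor. Indeed, this holds for generic parameters, as it does for the Weyl groups, and Specht modules span all the groups involved. Let $\alpha$ be the antipode of $R$. The algebra homomorphism $x\otimes y\mapsto\alpha(x)y$ then kills all properly induced modules, and it sends $1\otimes y$ to $y$. This proves that $L=V(\Lambda)$.

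By Theorem \ref{t:main}, applied to $P$ and to $1$, and by Theorem \ref{t:A}, the two sides of Theorem \ref{t:span}(i) now have the same number of elements for each central character. Finally, the weight multiplicities of $V(\Lambda_c)$ are counted by $e$-regular partitions.
\end{proof}

\section{Consequences for modular representations of $p$-adic groups}\label{s:padic}

Let $F$ be a non-Archimedean local field whose residue field has $q_F$ elements. Let $\ell$ be a prime that does not divide $q_F(q_F^2-1)$, let $k=\overline{\mathbb F}_\ell$, and let $q$ be the image of $q_F$ in $k$. Let $G_n$ be one of the split groups $Sp(2n,F)$, $SO(2n+1,F)$ or $O(2n,F)$, and let $\mathcal I$ be an Iwahori subgroup of its identity component. By the Iwahori--Matsumoto presentation (see \cite[section 4.2]{CH}), the Hecke algebra of $(G_n,\mathcal I)$ over $k$ is $\CH_n$, with
\[(a,b)=(q,-1),\qquad (q^{1/2},-q^{1/2}),\qquad (1,-1)\]
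respectively.

\begin{theorem}\label{t:padic}
The number of irreducible smooth $k$-representations $V$ of $G_n$ such that $V^{\mathcal I}$ is nonzero and has central character $\nu$ is
\[\sum_{\fm\text{ aperiodic}}\dim L_{\nu-|\fm|}.\]
If the order $e$ of $q_F$ modulo $\ell$ is odd, this is the number of triples in Corollary \ref{c:generic}. Moreover, the class of each $V^{\mathcal I}$ is a rational linear combination of reductions modulo $\ell$ of modules for the Iwahori--Hecke algebra in characteristic zero.
\end{theorem}

\begin{proof}
The pro-order of $\mathcal I$ is prime to $\ell$. Hence $V\mapsto V^{\mathcal I}$ is a bijection from the irreducible representations with nonzero $\mathcal I$-fixed vectors to the simple $\CH_n$-modules \cite[chapter I]{Vi}. The first claim is therefore Theorem \ref{t:main}. Note that $\ell\ne2$. So if $e$ is odd, then $-1\notin q^\bZ$, and Corollary \ref{c:generic} applies in all three cases.

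For the last claim, we use Theorem \ref{t:span}(ii). The space $K(\CC_m)$ is spanned by Specht modules. The algebra $\CR_A\cong S(\fn^*)$ is generated by one dimensional modules, since their characters include the coordinate functions of the $E_{rs}$. Both kinds of modules lift to characteristic zero, and induction commutes with reduction.
\end{proof}

\begin{example}
Let $G_2=Sp(4,F)$ and suppose that $q^2=-1$ in $k$. Then $\Lambda=\Lambda_{q^{-1}}+\Lambda_{-1}$. Take $\nu=[q]+[-1]$, the central character of the trivial representation. There are two aperiodic multisegments of content $\nu$. The spaces $L_0$, $L_{[q]}$ and $L_{[-1]}$ are one dimensional, and $\dim L_\nu=2$, whereas $\dim V(\Lambda)_\nu=3$. The theorem gives $2+1+1+2=6$ representations. They correspond to the six one dimensional $\CH_2$-modules with this central character. This shows that the hypothesis on $a$ and $b$ in Corollary \ref{c:generic} cannot be dropped.
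\end{example}

\end{document}
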